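# Invariant Measures and Saddle Points for Arbitrary Birational Surface Maps

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

Let $f:X\to X$ be a bimeromorphic self-map of a compact Kähler surface, with indeterminacy set $I(f)$. By a theorem of Diller and Favre [DF], the surface can be modified so that

$$\bigcup_{n\ge0}f^{-n}I(f)\cap\bigcup_{n\ge0}f^nI(f^{-1})=\emptyset. \tag{1}$$

We assume (1), and we assume that the spectral radius $\rho$ of $f^*$ on $H^{1,1}(X)$ exceeds 1. We also take $X$ to be rational, since otherwise $f$ is conjugate to an automorphism [DF]. There are then positive closed currents $\mu^\pm$ with $f^*\mu^+=\rho\mu^+$ and $f_*\mu^-=\rho\mu^-$. The basic problem is to form their product and to show that it governs the dynamics.

Bedford and Diller [BD] did this under the energy condition

$$\sum_{n\ge0}\rho^{-n}\log\operatorname{dist}(f^nI(f^{-1}),I(f))>-\infty. \tag{2}$$

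They proved that $\mu^+\wedge\mu^-$ is a mixing invariant probability measure which charges no curve, and whose Lyapunov exponents have opposite signs and modulus at least $\frac18\log\rho$. Under the same condition, Dujardin [Du2] raised this bound to $\frac12\log\rho$, showed that the entropy is $\log\rho$, and proved that saddle points equidistribute.

Condition (2) holds, on a suitable model, for maps defined over number fields [JR], but it can fail [Fav, DG]. Weaker integrability and energy hypotheses are used in [DG, DDG2, DDG3]. Recently Luo and Zhou [LZ] proved that there is at most one *adapted* measure of entropy $\log\rho$, that is, one which integrates the logarithm of the distance to the indeterminacy and critical sets. To our knowledge, every existence result so far has required some additional hypothesis, and even the equality $h_{top}(f)=\log\rho$ has remained open. We show that no hypothesis is needed.

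Write $\mu^+=\omega^++dd^cg^+$ with $\omega^+$ smooth. As in [BD], a *regularizing sequence* for $g^+$ is a sequence of smooth functions $g_j$ decreasing to $g^+$, with $dd^cg_j$ uniformly bounded below. Let $\mathrm{SPer}_n$ be the set of saddle fixed points of $f^n$ whose orbits avoid $I(f)\cup I(f^{-1})$.

**Theorem.** *Let $f$ be a birational map of a rational surface which satisfies (1) and $\rho>1$.*

*(a) For every regularizing sequence, $(\omega^++dd^cg_j)\wedge\mu^-$ converges to the same probability measure $\mu=\mu^+\wedge\mu^-$. This measure charges no curve.*

*(b) $\mu$ is invariant and mixing, and $h_\mu(f)=h_{top}(f)=\log\rho$.*

*(c) At $\mu$ almost every point there are independent tangent vectors $e^s,e^u$ with*

$$\limsup_{n\to\infty}\frac1n\log\|Df^ne^s\|\le-\frac{\log\rho}2,\qquad \limsup_{n\to\infty}\frac1n\log\|Df^{-n}e^u\|\le-\frac{\log\rho}2 .$$

*(d) $\rho^{-n}\sum_{x\in\mathrm{SPer}_n}\delta_x$ converges to $\mu$.*

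In general $\mu$ is not adapted [DDG2, §4.4], which is why (c) is stated without appeal to Oseledec's theorem. For birational surface maps, the Theorem establishes the conjecture of Guedj [Gue, Conjecture 3.2] except for its uniqueness assertion. On that point we obtain only that every adapted measure of maximal entropy equals $\mu$ (Corollary 5.3). We do not know whether there can be a second, non-adapted one.

Our starting point is [Du2]. There Dujardin proved that (b) and (c) hold for the normalized *geometric* intersection of $\mu^+$ and $\mu^-$, provided that it is nonzero, and he asked for an argument that verifies this without (2). We supply one by producing a horseshoe. For this we discard the orbits that come within $e^{-M}$ of $I(f)$, using logarithmic cutoff functions. Each cutoff has energy of order $1/M$, while the truncated potentials have energy of order $M$. The resulting error is therefore independent of $M$, and (1) makes it small. Parts (a) and (d) need a substitute for Pesin theory, which we obtain from holomorphic motions and separate analyticity.

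The paper is organized as follows. In §1 we collect the known facts about $\mu^\pm$. In §2 we construct horseshoes with entropy close to $\log\rho$, and in §3 we deduce (b) and (c). §4 contains an inclination lemma for typical orbits. It is used in §5 to prove (d) and in §6 to prove (a).

## 1. Invariant Currents

We fix a Kähler form $\beta$ and write $\beta_n=f^{n*}\beta$ and $I^\pm=I(f^{\pm1})$. Discs in $\mathbf C$ are denoted by $D(t,r)$, and $D_r=D(0,r)$. For each $a\in X$ we fix a function $\ell_a\le0$, smooth off $a$, with $\ell_a=\log\operatorname{dist}(\cdot,a)+O(1)$ and $dd^c\ell_a\ge-C\beta$, uniformly in $a$. Every statement about $f$ and $\mu^+$ has a counterpart for $f^{-1}$ and $\mu^-$.

The following facts come from [DF] and [BD, §§1, 2, 5]. By (1), all backward iterates of $f$ are holomorphic near $I^+$, and $I(f^n)=\bigcup_{j<n}f^{-j}I^+$. Let $\Omega\ni\beta$ be the span of a set of Kähler forms whose classes form a basis of $H^{1,1}(X,\mathbf R)$. For $\eta\in\Omega$ we have

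$$f^*\eta=A\eta+dd^c\gamma_\eta,\qquad |\gamma_\eta|\le C\|\eta\|\,(1+|\log\operatorname{dist}(\cdot,I^+)|), \tag{3}$$

where $A\eta\in\Omega$ and $\gamma_\eta$ are linear in $\eta$, and $\gamma_\eta$ is smooth off $I^+$. If $\eta$ is Kähler, then $\gamma_\eta$ is quasi-psh and tends to $-\infty$ at $I^+$.

There is an invariant splitting $\Omega=\mathbf R\omega^+\oplus N$, where $A\omega^+=\rho\omega^+$ and $A|_N$ has spectral radius at most 1. The potential of $\mu^+$ is

$$g^+=\sum_{j\ge0}\rho^{-j-1}\gamma_{\omega^+}\circ f^j .$$

We normalize so that $\int\mu^\pm\wedge\beta=\int\omega^+\wedge\mu^-=1$. Then $\beta-\omega^+\in N$ and $\rho^{-n}\beta_n\to\mu^+$. The current $\mu^+$ is extremal and charges no curve. Finally, for each $t>1$ there are $C_1,C_2>0$ such that for all $n$ and $r$

$$\operatorname{Vol}\{x:\operatorname{dist}(f^nx,I^+)<r\}\le C_1r^{C_2/t^n}. \tag{4}$$

This is the estimate of [DF, §6], in the form used in [BD, Proposition 2.4].

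A *flow box* is a compact family of disjoint holomorphic graphs, called plaques, in a coordinate bidisc. A current is *uniformly laminar* if it is locally the integral of the plaques of a flow box against a transverse measure. We call a disc *stable* if it lies in a leaf of the support of a uniformly laminar current dominated by $\mu^+$. *Unstable* discs are defined in the same way from $\mu^-$. We use three results of Dujardin.

**(L1)** [Du2, Theorem 2.4 and §3]. Two stable discs have no isolated point of intersection. The restriction of $\mu^+$ to a flow box of stable discs is uniformly laminar, and countably many such flow boxes carry $\mu^+$. The resulting transverse measure has no atoms, and it is holonomy invariant and ergodic. Wherever $f$ is biholomorphic, it multiplies this measure by $\rho$.

**(L2)** [Du2, Remark 2.5 and §3]. For almost every stable plaque $\Delta$, each $f^n$ with $n\ge0$ is biholomorphic near $\Delta$. The images of a compact subset of $\Delta$ have diameter $O(n\rho^{-n/2})$.

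**(L3)** [Du1, §4]; see also [DDG3]. Each point of $X$ has a coordinate neighborhood with the following property. For almost every translate of the grid of cubes of side $r$, there is a current $T_r\le\mu^+$, uniformly laminar in each cube, such that $\mu^+-T_r$ has mass at most $Cr^2$.

The *geometric intersection* $\dot\mu$ of $\mu^+$ and $\mu^-$ is a finite measure [Du2, §4.1]. It is carried by countably many transverse intersections of a stable and an unstable flow box, and on each of them it is the product of the transverse measures.

**Theorem 1.1** (Dujardin [Du2, Theorem 1]). *If some stable disc meets some unstable disc at an isolated point, then $\dot\mu\ne0$. The measure $\dot\mu/\|\dot\mu\|$ is then invariant and mixing, and its entropy is $\log\rho=h_{top}(f)$.*

Since the transverse measures have no atoms, $\dot\mu$ charges no curve. By (L2) and the Cauchy estimates, it satisfies (c).

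## 2. Horseshoes

Until the last step of this section we are free to replace $f$ by an iterate. So we assume that each point of $I^+$ which is periodic for $f^{-1}$ is fixed.

For $p\in I^+$ put $p_j=f^{-j}p$, and call $p$ *free* if $p_j\notin I^+$ for all $j\ge1$. In that case every $f^{-j}$ is locally biholomorphic at $p$, because $f^{-1}$ maps its critical set into $I^+$. Let $I_1$ consist of the fixed points in $I^+$ at which $Df^{-1}$ is nilpotent. Let $I_0$ consist of the other fixed points in $I^+$ together with the free points. There is an integer $J$ such that each $p\in I^+$ has $p_j\in I_0\cup I_1$ for some $0\le j\le J$.

**Lemma 2.1.** *Let $p\in I_0$ and $K\ge1$. There are coordinates $(x,y)$ centered at $p$ and $(x',y')$ centered at $p_K$ in which*

$$f^{-K}(x,y)=(x,x^\kappa y),\qquad 0\le\kappa\le CK .$$

*Here $C$ does not depend on $K$, and $\kappa=0$ if $p$ is free.*

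*Proof.* The free case is clear. Suppose that $p$ is fixed, and put $h=f^{-1}$. Then $Dh(p)$ has one zero and one nonzero eigenvalue. Choose $x'$ so that $x=x'\circ h^K$ is a coordinate, and write $h^K=(x,\phi(x,y))$.

The critical set of $h^K$ near $p$ is collapsed to $p$, so it lies in $\{x=0\}$. Thus $\partial_y\phi$ is $x^\kappa$ times a unit, and $\phi=a(x)+x^\kappa\tilde y$ for a new coordinate $\tilde y$. Replacing $y'$ by $y'-a(x')$ gives the normal form.

The integer $\kappa$ is the multiplicity at $p$ of the Jacobian of $h^K$. The Jacobian of $h$ is a unit times $x_1^{\kappa_1}$, where $x_1$ is a coordinate with $\ker dx_1=\ker Dh(p)$. Each $x_1\circ h^i$ has nonzero differential at $p$, so the chain rule gives $\kappa=K\kappa_1$. $\square$

We abbreviate $d\varphi\wedge d^c\varphi\wedge\beta$ to $|\nabla\varphi|^2$.

**Lemma 2.2.** *Let $\Theta$ be a Lipschitz function with compact support in $X-I(f^n)$, and put $m=\int\Theta^2\beta_n\wedge\beta$ and $\mathcal E=\int|\nabla\Theta|^2$. Let $u$ be Lipschitz on $X$ with $|u|\le T$ and $dd^cu\ge-R\beta$. Then*

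$$\int\Theta^2|\nabla(u\circ f^n)|^2\le C(TRm+T^2\mathcal E),$$

$$\Big|\int\Theta^2dd^c(u\circ f^n)\wedge\beta\Big|\le C\big(\sqrt{TRm\mathcal E}+T\mathcal E\big),$$

*where $C$ is an absolute constant.*

*Proof.* Put $U=u\circ f^n+T$, so that $0\le U\le 2T$, and put $Q=\int\Theta^2|\nabla U|^2$. Integration by parts and the Schwarz inequality give

$$Q=-\int\Theta^2U\,dd^cU\wedge\beta-2\int\Theta U\,d\Theta\wedge d^cU\wedge\beta\le2TRm+4T\sqrt{\mathcal EQ}.$$

This proves the first estimate. The second follows from $|\int\Theta^2dd^cU\wedge\beta|\le2\sqrt{\mathcal EQ}$. $\square$

**Proposition 2.3.** *For each $t\in(1,\rho)$ there are a neighborhood $U$ of $I^+\cup I^-$ and a constant $c>0$ such that the sets $X_n=\{z:f^jz\notin U\text{ for }0\le j<n\}$ satisfy*

$$\int_{X_n}\beta_n\wedge\beta\ge ct^n .$$

*Proof.* We use an integer $K\ge\max(J,1)$ and a number $M$ which is large in terms of $K$. Constants written $C$ depend on neither, and those written $C_K$ or $c_K$ do not depend on $M$.

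*Step 1: the cutoffs.* Let $\chi$ be the continuous function which is 0 on $(-\infty,-2]$, is 1 on $[-1,\infty)$, and is affine in between. For $p\in I_0$, use the coordinates of Lemma 2.1 to define $\chi_p=\chi(M^{-1}\log\max(|x|,|y|))$ near $p$, and extend it by 1.

Let $\Theta_0:X\to[0,1]$ vanish within distance $e^{-M}$ of $I(f^K)$ and equal 1 beyond distance $2e^{-M}$, with Lipschitz constant $e^M$. Then $\int|\nabla\Theta_0|^2\le C_Ke^{-2M}$. Put $\Theta_n=\Theta_0$ for $n\le K$, and for $n\ge K$ put

$$\Theta_{n+1}=\Theta_n\prod_{p\in I_0}\chi_p\circ f^n\prod_{q\in I^-}\chi\big(M^{-1}\ell_q\circ f^{n-K}\big).$$

We claim that

$$\operatorname{dist}(f^jz,I^+)\ge c_Ke^{-2M}\qquad\text{if }\Theta_n(z)\ne0\text{ and }j<n. \tag{5}$$

This shows inductively that the definition makes sense.

If $j<K$, then (5) holds because $f^{-j}$ is Lipschitz near $I^+$ and maps $I^+$ into $I(f^K)$. Let $j\ge K$. The distance to $p\in I_0$ is controlled by $\chi_p$. A point $p\in I_1$ is attracting for $f^{-1}$, so $\operatorname{dist}(f^jz,p)\ge c\operatorname{dist}(z,p)\ge ce^{-M}$. For any other $p\in I^+$, choose $i\le J$ with $p_i\in I_0\cup I_1$, and use the bound at time $j-i$ together with the Lipschitz continuity of $f^{-i}$ near $p$. This proves (5).

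Define

$$m_n=\int\Theta_n^2\beta_n\wedge\beta,\qquad e_n=M\int|\nabla\Theta_n|^2,\qquad a_n(\eta)=\int\Theta_n^2f^{n*}\eta\wedge\beta\quad(\eta\in\Omega).$$

*Step 2: the energy.* We show that for $n\ge K$

$$\sqrt{e_{n+1}}\le\sqrt{e_n}+CK^2\sqrt{m_{n-K}+e_{n-K}}. \tag{6}$$

It suffices to bound $M\int\Theta_n^2|\nabla\xi|^2$ by $CK^4(m_{n-K}+e_{n-K})$ for each new factor $\xi$ in $\Theta_{n+1}$. Note that $\Theta_n\le\Theta_{n-K}$. For the factor attached to $q\in I^-$, apply Lemma 2.2 at time $n-K$ to $u=\max(\ell_q,-2M)$.

Now let $\xi=\chi_p\circ f^n$. We need only consider points $z$ with $\Theta_n(z)\neq0$ and $f^nz=(x,y)$, where $e^{-2M}\le\max(|x|,|y|)\le e^{-M}$. There $f^{n-K}z=(x',y')=(x,x^\kappa y)$, and

$$\log\max(|x|,|y|)=\max\big(\log|x'|,\ \log|y'|-\kappa\log|x'|\big).$$

If $\kappa>0$, then $p_K=p$ and $|y'|\le|x'|$, so (5) gives $|x'|\ge e^{-3M}$. Put $T=(3\kappa+3)M$. In all cases, each logarithm that occurs in the larger of the two terms exceeds $-T$.

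In the chart at $p_K$, define

$$u_1=\max\big\{\log|x'|,\ -T,\ 2(T/M)(\ell_{p_K}+C_K)\big\}.$$

If $C_K$ is large, the last term dominates near the boundary of the chart, and we use it to extend $u_1$ to $X$. For large $M$ we have $|u_1|\le T$ and $dd^cu_1\ge-CK\beta$. Moreover $u_1=\max(\log|x'|,-T)$ wherever $\max(|x'|,|y'|)\le e^{-M}$. Define $u_2$ in the same way from $y'$. Then, almost everywhere on $\{\Theta_n\ne0\}$,

$$M|\nabla\xi|\le(\kappa+1)|\nabla(u_1\circ f^{n-K})|+|\nabla(u_2\circ f^{n-K})| .$$

Lemma 2.2 at time $n-K$ now gives (6).

*Step 3: the mass.* Given $\delta>0$, we show that if $M$ is large, then for all $n\ge K$

$$\|a_{n+1}-a_n\circ A\|\le C\big(\delta(m_n+e_n)+\sqrt{m_ne_{n+1}}+e_{n+1}\big). \tag{7}$$

Let $\eta$ be one of the Kähler forms spanning $\Omega$. By (3),

$$a_{n+1}(\eta)-a_n(A\eta)=\int(\Theta_{n+1}^2-\Theta_n^2)f^{n*}A\eta\wedge\beta+\int\Theta_{n+1}^2dd^c(\gamma_\eta\circ f^n)\wedge\beta .$$

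By (5) we may replace $\gamma_\eta$ by $\max(\gamma_\eta,-CM)$ in the second integral. Lemma 2.2 then bounds that integral by $C(\sqrt{m_ne_{n+1}}+e_{n+1})$.

The first integrand vanishes unless $f^nz$ is within $C_Ke^{-M}$ of the finite set $I_0\cup f^KI^-$. Choose a smooth $u$ with $|u|\le1$ and $dd^cu\ge-\beta$, such that $dd^cu\ge\delta^{-1}\beta$ on a neighborhood $V$ of this set. To obtain one, cut off small multiples of $\log(\|z\|^2+s^2)/|\log s|$ in local coordinates, with $s$ small. By Lemma 2.2,

$$\delta^{-1}\int_{f^{-n}V}\Theta_n^2\beta_n\wedge\beta\le\int\Theta_n^2\big(\beta_n+dd^c(u\circ f^n)\big)\wedge\beta\le C(m_n+e_n).$$

This proves (7).

*Step 4: induction.* Fix $t'\in(1,t)$ and a norm on $N$ for which $\|A|_N\|\le t'$. Scale it so that $\eta\mapsto\int\eta\wedge\beta$ has norm at most $1/2$ on $N$. Put $\alpha_n=a_n(\omega^+)$ and $b_n=\|a_n|_N\|$. We show that for small $\epsilon>0$, and suitable $K$ and $M$, we have for all $n$

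$$b_n\le\alpha_n,\qquad e_n\le\epsilon\alpha_n,\qquad \alpha_n\ge t\alpha_{n-1}\ \ (\text{if }n\ge1). \tag{8}$$

For $n\le K$, as $M\to\infty$ we have $e_n\to0$ and $a_n(\eta)\to\int A^n\eta\wedge\beta$. So (8) holds in this range when $M$ is large.

Suppose that (8) holds up to some $n\ge K$. Then $m_j\le C\alpha_j$ for $j\le n$, and (6) gives

$$\sqrt{e_{n+1}}\le\big(\sqrt\epsilon+CK^2t^{-K/2}\big)\sqrt{\alpha_n}\le\sqrt{t\epsilon\alpha_n},$$

provided that $K$ is large in terms of $\epsilon$. The right side of (7) is then at most $C(\delta+\sqrt\epsilon)\alpha_n$.

Choose $\epsilon$ and $\delta$ so that $C(\delta+\sqrt\epsilon)\le\min(\rho-t,\,t-t')$, then choose $K$, and then $M$. We obtain $\alpha_{n+1}\ge t\alpha_n\ge b_{n+1}$ and $e_{n+1}\le\epsilon\alpha_{n+1}$, which is (8) for $n+1$.

It follows that $m_n\ge c\alpha_n\ge c't^n$. Let $U$ be the $e^{-3M}$-neighborhood of $I^+\cup I^-$. The support of $\Theta_{n+K}$ lies in $X_n$. On it, by (5), $\beta_{n+K}$ is bounded by a multiple of $\beta_n$ that does not depend on $n$. The Proposition follows. $\square$

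By a *horseshoe* we mean an infinite, compact, totally disconnected, transitive, locally maximal hyperbolic set of saddle type.

**Theorem 2.4.** *For each $\epsilon>0$, the map $f$ has a horseshoe which is disjoint from $I^+\cup I^-$ and has entropy greater than $\log\rho-\epsilon$.*

*Proof.* Take $t$ and $U$ as in Proposition 2.3. Embed $X$ in a sphere, and extend $f|_{X-U}$ to a $C^\infty$ self-map of the sphere. By Fubini's theorem, for each $n$ there is a coordinate disc $D$, taken from a fixed compact family, such that $f^n|_{D\cap X_n}$ has area at least $ct^n$.

Yomdin's theorem [Y] states that for each $\delta>0$ there is $r>0$ such that a Bowen ball of order $n$ and radius $r$ contributes $O(e^{\delta n})$ to this area, uniformly in the ball and the disc. So $X_n$ contains an $(n,r)$-separated set with at least $c't^ne^{-\delta n}$ elements. Misiurewicz's proof of the variational principle [KH, §4.5], followed by ergodic decomposition, gives an ergodic measure $\nu$ supported in $X-U$ with entropy greater than $\log t-2\delta$.

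If $f$ was replaced by an iterate, we now average $\nu$ to make it invariant under the original map. Its support still avoids $I^+\cup I^-$, so $f$ is biholomorphic near the support. By Ruelle's inequality for $f$ and $f^{-1}$, the measure $\nu$ has one positive and one negative complex Lyapunov exponent.

Katok's theorem ([KH, Supplement]; see [ACW] for arbitrary dimension) states that every neighborhood of the support of an ergodic hyperbolic measure of positive entropy contains horseshoes with entropy arbitrarily close to that of the measure. Its proof uses the map only near the support, so it applies to $\nu$. Finally, let $t\to\rho$ and $\delta\to0$. $\square$

## 3. Geometric Intersection

The unstable manifolds of a horseshoe carry a current with a Hölder continuous potential. We show that such a current must meet $\mu^+$. The smoothing argument in the next proof is in the manner of [DNS].

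**Lemma 3.1.** *Let $S=dd^cv$, where $v$ is a Hölder continuous psh function on a coordinate ball, and let $\chi$ be a test function on the ball. Then for every $t>1$*

$$\int\chi\,\beta_n\wedge S=\rho^n\int\chi\,\mu^+\wedge S+O(t^n).$$

*Proof.* Let $\chi_1\ge0$ be a test function equal to 1 on the support of $\chi$. Put $\sigma=\chi_1\beta\wedge S$ and $\ell=\sum_{p\in I^+}\ell_p$. We first show that for every $t>1$

$$\int|\ell\circ f^j|\,d\sigma=O(t^j). \tag{9}$$

For $s>0$ let $u=(\max(\ell,-s)-\ell)\circ f^j$. Then $dd^cu$ is a difference of positive closed currents of mass $O(\rho^j)$, uniformly in $s$. Hence the gradient of $u$ has $L^1$ norm $O(\rho^j)$. By (4), $\|u\|_{L^1}\le Ct^je^{-cs/t^j}$.

Let $v_\epsilon$ be the mollification of $v$ at scale $\epsilon$, and let $\alpha$ be a Hölder exponent of $v$. Then

$$\int u\,d\sigma=\int\chi_1u\,\beta\wedge dd^cv_\epsilon+\int(v-v_\epsilon)\,dd^c(\chi_1u)\wedge\beta\le C\epsilon^{-2}\|u\|_{L^1}+C\epsilon^\alpha\rho^j .$$

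The right side is bounded if $\epsilon$ is a small multiple of $\rho^{-j/\alpha}$ and $s$ is a large multiple of $(j+1)t^j$. Since $|\ell\circ f^j|\le s+u$ and $t>1$ is arbitrary, (9) follows.

Put $\eta=\beta-\omega^+\in N$. Iterating (3) gives $\beta_n-\rho^n\mu^+=A^n\eta+dd^cG_n$, where

$$G_n=\sum_{j<n}\gamma_{A^j\eta}\circ f^{n-1-j}-\sum_{j\ge n}\rho^{n-1-j}\gamma_{\omega^+}\circ f^j .$$

By (3) and (9), both $\|A^n\eta\|$ and $\int|G_n|\,d\sigma$ are $O(t^n)$ for every $t>1$. Since $\int\chi\,dd^cG_n\wedge S=\int G_n\,dd^c\chi\wedge S$, the Lemma follows. $\square$

The next argument is due to Dujardin [Du1].

**Lemma 3.2.** *Let $S=dd^cv$ be as in Lemma 3.1. If $\mu^+\wedge S\ne0$, then there is a stable disc on which $v$ is not harmonic.*

*Proof.* Choose a test function $\chi\ge0$, supported in a chart as in (L3), with $\int\chi\,\mu^+\wedge S=2\delta>0$. By averaging over translates of the grid of side $r$, we find a translate and cutoff functions $0\le\chi_Q\le1$, compactly supported in the cubes $Q$, such that

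$$\sum_Q\int\chi\chi_Q\,\mu^+\wedge S\ge\delta,\qquad \|dd^c(\chi\chi_Q)\|_\infty\le Cr^{-2}.$$

The positive current $\mu^+-T_r$ is closed in each cube. If $x_Q$ denotes the center of $Q$, then

$$\sum_Q\int\chi\chi_Q(\mu^+-T_r)\wedge S=\sum_Q\int(v-v(x_Q))\,dd^c(\chi\chi_Q)\wedge(\mu^+-T_r)=O(r^\alpha).$$

So for small $r$ we have $T_r\wedge dd^cv\ne0$ in some cube, and $v$ fails to be harmonic on some plaque of $T_r$. $\square$

**Theorem 3.3.** *There is a saddle periodic point $p$, with orbit disjoint from $I^+\cup I^-$, such that $W^s_{loc}(p)$ is a $C^1$ limit of stable discs and $W^u_{loc}(p)$ is a $C^1$ limit of unstable discs. In particular, $\dot\mu\ne0$.*

*Proof.* By Theorem 2.4, some iterate $F$ of $f$ has a horseshoe $\Lambda$ near which it is biholomorphic and on which it is conjugate to the full 2-shift. Let $p\in\Lambda$ be a fixed point. Choose coordinates in which $W^s_{loc}(p)=\{z=0\}$ and $W^u_{loc}(p)=\{w=0\}$.

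For $a$ in a small cylinder about $p$ in $\Lambda\cap W^s_{loc}(p)$, the local unstable manifolds $W_a$ are disjoint graphs $w=\psi_a(z)$, with $\psi_a:D_1\to D_{1/2}$. Let $m$ be the uniform Bernoulli measure on this cylinder, and put

$$v(z,w)=\int\log|w-\psi_a(z)|\,dm(a).$$

Up to a constant factor, $S=dd^cv$ is $\int[W_a]\,dm(a)$.

Suppose that the itineraries of $a$ and $a'$ differ at time $-k$. Since $F^{-1}$ is Lipschitz on $\Lambda$, we have $|\psi_a(0)-\psi_{a'}(0)|\ge e^{-Ck}$. Harnack's inequality for $\log|\psi_a-\psi_{a'}|$ gives a bound of the same form on $D_{1/2}$. Hence $m\{a:|w-\psi_a(z)|<r\}\le Cr^\alpha$ for some $\alpha>0$ and all $z\in D_{1/2}$. Truncating the logarithm at $\log r$ therefore changes $v$ by $O(r^\alpha)$, and it produces a function with Lipschitz constant $O(1/r)$. Thus $v$ is Hölder continuous.

The image under $F^k$ of a neighborhood of $a$ in $W_a$ of fixed size contains at least $c2^k$ disjoint local unstable manifolds of fixed size. So its area grows exponentially, and Lemma 3.1 forces $\mu^+\wedge S\ne0$. By Lemma 3.2, some stable disc $\Delta$ meets some $W_a$ at an isolated point.

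There are points $a'\ne a$ arbitrarily close to $a$ with $W_{a'}\subset W^u(p)$. By [BLS1, Lemma 6.4], $\Delta$ meets such a $W_{a'}$ transversally. The inclination lemma now shows that $F^{-k}\Delta$ contains discs converging to $W^s_{loc}(p)$. These are stable discs, because $F$ is biholomorphic near $\Lambda$ and $f^*\mu^+=\rho\mu^+$.

The same argument applies to $f^{-1}$ with the same point $p$. The two resulting families of discs meet transversally near $p$. $\square$

From now on $\mu$ denotes $\dot\mu/\|\dot\mu\|$. By Theorems 1.1 and 3.3, it satisfies (b) and (c). We identify it with the wedge product in §6.

## 4. An Inclination Lemma

A *product box* consists of a chart $(z,w)$ defined near $\overline D_3\times\overline D_3$, a flow box $\mathcal L^+$ of stable plaques $z=\phi(w)$, and a flow box $\mathcal L^-$ of unstable plaques $w=\psi(z)$, with the following properties:

- all the functions $\phi$ and $\psi$ map $\overline D_3$ into $D_{1/10}$;
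- the transverse measures $\sigma^\pm$ of $\mathcal L^\pm$ are nonzero;
- for every $n\ge0$, the map $f^{\pm n}$ is biholomorphic near $\mathcal L^\pm$ and sends each plaque to a set of diameter at most $\epsilon_n$, where $\epsilon_n\to0$.

We denote the box by $P=\mathcal L^+\cap\mathcal L^-$, so that $\dot\mu|_P=\sigma^+\otimes\sigma^-$. By (L2) and Egorov's theorem, countably many product boxes carry $\mu$.

The stable and unstable plaques through $x\in P$ are denoted by $\Delta(x)$ and $W(x)$. We identify an unstable plaque $W$ with $D_3$ by means of $z$, and write $\sigma_W$ for the copy of $\sigma^+$ on $W\cap P$. We put $L_w=D_3\times\{w\}$, and let $x_w$ be the point where $\Delta(x)$ meets $L_w$.

Our aim is to show that $f^nL_w$ usually follows the unstable plaque through $f^nx$. No bounds on derivatives are available, so we use compactness instead.

**Lemma 4.1.** *Fix a product box $P$ and numbers $B,\epsilon>0$. There is $r>0$ such that for every $\tau>0$ there is $\delta>0$ with the following property.*

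*Let $W$ be an unstable plaque of $P$. Let $\Phi=\varphi\circ h:W\to X$, where $h$ is a 3-quasiconformal homeomorphism of $D_3$ fixing 0, and $\varphi$ is holomorphic with area at most $B$. Put $E=\{t\in W:\operatorname{dist}(\Phi(t),t)\le\delta\}$. Then for all $t\in E\cap P$ outside a set of $\sigma_W$-measure $\epsilon$, there is a domain containing $E\cap D(t,r/2)$ which $\Phi$ maps homeomorphically onto a graph over $D(t,r)$ lying within $\tau$ of $W$.*

*Proof.* We first find $r>0$ such that, whenever $\delta\le r$, the following holds for all $t\in E\cap P$ outside a set of measure $\epsilon/2$:

$(*)$ $\Phi$ maps a domain containing $D(t,r)$ homeomorphically onto a graph in the chart, over a domain containing $D(t,2r)$.

If there is no such $r$, take counterexamples with $r=1/k$, and let $E_k$ be the sets on which $(*)$ fails. Pass to a subsequence along which $W_k\to W$ and $h_k$ converges to a homeomorphism $h$. By the compactness theorem for holomorphic discs of bounded area, we may also assume that $\varphi_k\to\varphi$ locally uniformly off a finite set. Finally, we may assume that $\sigma_{W_k}|_{E_k}$ converges to a measure $\sigma'$. This measure is nonzero and at most $\sigma_W$, so its support has no isolated points.

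Off a finite set, $\varphi\circ h$ is the identity on $\operatorname{supp}\sigma'$. Hence there is a point $t_0\in\operatorname{supp}\sigma'$ near which the convergence is uniform, and such that $z\circ\varphi$ has nonzero derivative at $h(t_0)$. For large $k$, the map $z\circ\Phi_k$ is then injective on a fixed neighborhood of $t_0$ and covers a fixed disc about $t_0$. So $(*)$ holds at the points of $E_k$ near $t_0$, which is a contradiction.

Next discard the points $t$ with $\sigma_W(E\cap D(t,r))<c\epsilon r^2$. If $c$ is a small absolute constant, they have measure at most $\epsilon/2$. For a remaining point $t$, the graph in $(*)$ differs from $W$ by a uniformly bounded holomorphic function $u$ on $D(t,2r)$. This function is $O(\delta)$ at $z(\Phi(t'))$ for each $t'\in E\cap D(t,r)$.

Any limit of such functions as $\delta\to0$ vanishes on the support of a nonzero measure without atoms, carried by the closed disc of radius $r$. So the limit vanishes identically. Thus $|u|<\tau$ on $D(t,r)$ when $\delta$ is small. For small $\delta$, the part of the graph over $D(t,r)$ also contains $\Phi(E\cap D(t,r/2))$. $\square$

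Let $x\in P\cap f^{-n}P$. We say that $w\in D_1$ is *$\tau$-good for $x$* if $L_w$ contains a disc with the following two properties:

- $f^n$ maps it bijectively onto a graph over $D_2$ lying within $\tau$ of $W(f^nx)$;
- it contains $y_w$ for every $y\in P$ with $f^ny\in P\cap W(f^nx)$.

**Proposition 4.2.** *For each $\tau>0$, the set of pairs $(x,w)\in(P\cap f^{-n}P)\times D_1$ such that $w$ is not $\tau$-good for $x$ has $(\mu\times\text{area})$-measure tending to zero as $n\to\infty$.*

*Proof.* *Step 1: small graphs.* Let $P'$ be a second product box. Let $W'$ be an unstable plaque of $P'$ which contains $f^nx$ for some $x\in P$. For large $n$, (L1) shows that the small disc $f^{-n}W'$ lies in $W=W(x)$. We call it a *return* on $W$. Distinct plaques $W'$ give disjoint returns.

Write $W$ as $w=\psi(z)$, and fix $w_0\in D_1$. For $s\in D_2$, each stable plaque of $P$ meets the graph $w=(1-s)\psi(z)+sw_0$ exactly once. The $z$-coordinates of these points define a holomorphic motion of $W\cap P$ over $D_2$. By Słodkowski's theorem [S], its value at $s=1$ extends to a 3-quasiconformal homeomorphism $H$ of $\mathbf C$.

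We regard $H$ as a map from $W$ to the line $w=w_0$, so that $H(y)=y_{w_0}$ for $y\in W\cap P$. The returns have uniformly small diameter. By quasisymmetry their images under $H$ lie in $L_{w_0}$ for large $n$, and these images are disjoint.

For each return, consider

$$\Phi=f^n|_{L_{w_0}}\circ H\circ f^{-n}:W'\to X .$$

By the Riemann mapping theorem, it factors as in Lemma 4.1. If $y\in P$ lies in the return, then $\Phi(f^ny)=f^n(y_{w_0})$ is within $\epsilon_n$ of $f^ny$.

On each $W$, at most $\operatorname{Area}(f^nL_{w_0})/B$ returns give a map $\Phi$ of area greater than $B$. Since $f^{-n}$ multiplies the transverse measure of $\mu^-$ by $\rho^n$, the corresponding plaques $W'$ have transverse measure at most

$$\rho^{-n}\|\sigma^-\|\operatorname{Area}(f^nL_{w_0})/B .$$

The integral of this over $w_0\in D_1$ is at most $C/B$, because $\int\beta_n\wedge\beta=O(\rho^n)$. We apply Lemma 4.1 to all the other plaques.

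By the invariance of $\mu$, we reach the following conclusion. Given $\epsilon>0$, there is $r>0$ such that for every $\tau'>0$ and all large $n$, the pairs $(x,w)\in(P\cap f^{-n}P')\times D_1$ outside a set of measure $\epsilon$ satisfy:

$(**)$ Let $t=f^nx$, and let $W'$ be its unstable plaque in $P'$. Then $f^n$ maps some disc in $L_w$ bijectively onto a graph over $D(t,r)$ lying within $\tau'$ of $W'$. This disc contains $y_w$ whenever $y\in P$ and $f^ny\in W'\cap D(t,r/2)$.

*Step 2: enlarging the graphs.* Choose finitely many boxes $P'_i$ whose union has measure greater than $1-\epsilon$. Choose one $r$ which serves for all of them, with total exceptional measure $\epsilon$. Then fix $k$ so large that, for every unstable plaque $W$ of $P$, the diameter of $f^{-k}W$ is much smaller than $r$.

Let $x\in P\cap f^{-n}P$. For $(x,w)$ outside a set of measure $C\epsilon$, the point $t=f^{n-k}x$ lies in some $P_i'$, and $(**)$ holds at time $n-k$. The disc $f^{-k}W(f^nx)$ is then contained in $W'\cap D(t,r/2)$.

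The map $f^k$ is biholomorphic near the compact set $f^{-k}\mathcal L^-$. So if $\tau'$ is small in terms of $k$ and $\tau$, then $f^k$ carries a part of the graph in $(**)$ onto a graph over $D_2$ within $\tau$ of $W(f^nx)$. For large $n$ this part contains the required points $f^{n-k}(y_w)$, since they lie within $\epsilon_{n-k}$ of $f^{n-k}y$. Hence $w$ is $\tau$-good for $x$. As $\epsilon$ is arbitrary, the Proposition follows. $\square$

## 5. Saddle Points

Fix a product box $P$ and a number $0<\tau<1/10$. A *$\tau$-strip of order $n$* is a set

$$R=\{(Z(w,\zeta),w):w,\zeta\in D_{1/2}\}$$

on which $f^n$ is biholomorphic and satisfies $f^n(Z(w,\zeta),w)=(\zeta,Y(w,\zeta))$. Here $Z$ and $Y$ are holomorphic, and we require

$$|Z(w,\zeta)-\phi(w)|<\tau,\qquad|Y(w,\zeta)-\psi(\zeta)|<\tau$$

for some plaques $z=\phi(w)$ and $w=\psi(z)$ of $P$. Two strips of the same order which meet must coincide, by analytic continuation.

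The way we count strips follows [BLS2] and [Du2], where they are provided by Pesin theory. We construct them instead from the cross theorem of Bernstein, Siciak and Zaharjuta [JP, Chapter 5], in the following form.

*Let $F,E\subset D_1$ be nonempty measurable sets, each consisting of its own density points, and let $h_F,h_E$ be their relative extremal functions in $D_1$, normalized to take values in $[0,1]$. Then a bounded, separately holomorphic function on $(F\times D_1)\cup(D_1\times E)$ extends holomorphically, with the same bound, to $\{h_F(w)+h_E(\zeta)<1\}$.*

**Proposition 5.1.** *The number of $\tau$-strips of order $n$ is at least $(1-o(1))\,\mu(P)\rho^n$.*

*Proof.* We first show that the strips cover $P\cap f^{-n}P$ up to a set of measure $o(1)$. Let $x_1\in P\cap f^{-n}P$, and put $W^*=W(f^nx_1)$. We use small constants $\delta_0$, $\delta$ and $\tau'$, chosen in this order, and then take $n$ large.

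The transverse measure has no atoms. So, apart from a set of points $x_1$ whose measure tends to zero with $\delta_0$, uniformly in $n$, there is $x_2\in P$ with $f^nx_2\in P\cap W^*$ and

$$|\zeta_2-\zeta_1|\ge\delta_0,\qquad\text{where }\zeta_i=z(f^nx_i).$$

Write $\Delta(x_i)$ as $z=\phi_i(w)$.

Apply Proposition 4.2 to $f$ and to $f^{-1}$. Apart from a further set of points $x_1$ of measure $o(1)$, there are sets $F,E\subset D_1$, whose complements have area $o(1)$, with the following properties.

- For $w\in F$, the line $L_w$ avoids $I(f^n)$, and there is a univalent function $Z^w:D_2\to D_3$ such that $f^n(Z^w(\zeta),w)$ has first coordinate $\zeta$ and lies within $\tau'$ of $W^*$. The values $\phi_1(w)$ and $\phi_2(w)$ belong to $Z^w(D_{1/5})$.
- For $\zeta\in E$, there is a graph $z=Z_\zeta(w)$ over $D_2$, within $\tau'$ of $\Delta(x_1)$, which $f^n$ maps into $\{\zeta\}\times D_3$. It passes through the point $y_\zeta=f^{-n}(W^*\cap\{z=\zeta\})$.

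Put $E'=\{\zeta\in E:\delta/2<|\zeta-\zeta_1|<\delta\}$. We claim that if $\delta/\delta_0$ is small, then

$$Z^w(\zeta)=Z_\zeta(w)\qquad\text{for }(w,\zeta)\in F\times E'. \tag{10}$$

Let $\zeta\in E'$. Since $f^n\Delta(x_i)$ has diameter at most $\epsilon_n$, the graph of $Z_\zeta$ is disjoint from both plaques $\Delta(x_i)$. So the function

$$T=\frac{Z_\zeta-\phi_1}{\phi_2-\phi_1}$$

omits 0 and 1 on $D_2$. Koebe's distortion theorem, applied to $f^{-n}:W^*\to W(x_1)$, gives

$$|z(y_\zeta)-z(x_1)|\le C(\delta/\delta_0)\,|z(x_2)-z(x_1)| .$$

All plaques have slope at most $1/10$ over $D_2$, so $|T|\le C\delta/\delta_0$ at the point $w(y_\zeta)\in D_{1/10}$. By the theorems of Montel and Hurwitz, $\sup_{D_1}|T|$ tends to zero with $\delta/\delta_0$.

On the other hand, Koebe's theorems show that $Z^w(D_1)$ contains the disc about $\phi_1(w)$ of radius $c|\phi_2(w)-\phi_1(w)|$, where $c$ is an absolute constant. Hence $Z_\zeta(w)=Z^w(\zeta')$ for some $\zeta'$. Applying $f^n$ gives $\zeta'=\zeta$, which proves (10).

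Replace $F$ and $E'$ by their sets of density points. By (10), the two families define a single bounded, separately holomorphic function $Z$ on the cross. The second coordinate of $f^n(Z,w)$ defines another such function $Y$.

The sub-mean value inequality gives $h_F=o(1)$ and $h_{E'}\le1-c\delta^2$ on $D_{3/4}$. So for large $n$, both $Z$ and $Y$ extend to $D_{3/4}^2$. By the identity principle, $((Z,w),(\zeta,Y))$ always lies in the graph of $f^n$. If $\tau'$ is small enough, the two-constants theorem shows that on $D_{1/2}^2$ the functions $Z$ and $Y$ are within $\tau$ of the functions defining $\Delta(x_1)$ and $W^*$.

It remains to check that $f^n$ is biholomorphic on the resulting set $R$. Put $\pi(w,\zeta)=(Z(w,\zeta),w)$. The identity

$$\phi_1(w)=Z\big(w,\,z(f^n(\phi_1(w),w))\big)$$

holds for $w\in F\cap D_{1/2}$, and hence for all $w\in D_{1/2}$. So $R$ contains the part of $\Delta(x_1)$ over $D_{1/2}$, and in particular $x_1\in R$.

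Off $\pi^{-1}I(f^n)$ we have $z\circ f^n\circ\pi=\zeta$, so $\pi$ is injective there. No function $Z(w,\cdot)$ is constant, since the corresponding point would lie on $\Delta(x_1)$, which avoids $I(f^n)$. Thus $\pi$ has discrete fibers, so it is open and therefore injective. It follows that $f^n$ is holomorphic on $R$. The same reasoning, using $W^*$ and the points $y_\zeta$, shows that $f^{-n}$ is holomorphic on $f^nR$. So $R$ is a $\tau$-strip. Since $\delta_0$ is arbitrary, the covering assertion is proved.

Now let $R$ be any strip, and let $W$ be an unstable plaque of $P$. Then $f^n(W\cap R)$ is a graph over $D_{1/2}$ which meets each stable plaque once. By (L1), $\sigma_W(R\cap f^{-n}P)\le\rho^{-n}\|\sigma^+\|$. Integrating over $W$ gives

$$\mu(R\cap P\cap f^{-n}P)\le\rho^{-n}\mu(P).$$

Since $\mu$ is mixing, $\mu(P\cap f^{-n}P)\to\mu(P)^2$, and the Proposition follows. $\square$

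**Theorem 5.2.** *The measures $\rho^{-n}\sum_{x\in\mathrm{SPer}_n}\delta_x$ converge to $\mu$.*

*Proof.* Consider a $\tau$-strip with $\tau$ small. The map $(w,\zeta)\mapsto(Y,Z)$ sends $D_{1/2}^2$ into $D_{1/5}^2$, so it has a fixed point. This gives a fixed point of $f^n$ in the strip, at distance $O(\tau)$ from $P$. Its orbit avoids $I^+\cup I^-$, because $f^n$ is biholomorphic on the strip.

At this point $\partial_\zeta Z$ and $\partial_wY$ are $O(\tau)$, while $\partial_wZ$ and $\partial_\zeta Y$ have modulus at most $1/5$. So $Df^n$ preserves and expands the cone $|dz|\ge|dw|$, and $Df^{-n}$ does the same for the cone $|dw|\ge|dz|$. The point is therefore a saddle.

Under (1), the number of isolated points of period dividing $n$ is at most $\rho^n+o(\rho^n)$; see [DNT] and [LZ, Proposition 1.5]. So any limit $\nu$ of our measures has mass at most 1.

Since $\tau$ is arbitrary, Proposition 5.1 gives $\nu(P)\ge\mu(P)$ for every product box. Every compact subrectangle of $P$ of positive measure is again a product box, so $\nu\ge\mu|_P$. Hence $\nu\ge\mu$, and comparison of masses gives $\nu=\mu$. $\square$

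**Corollary 5.3.** *Every adapted invariant probability measure of entropy $\log\rho$ is equal to $\mu$.*

*Proof.* By [LZ, Theorem 1.1 and Proposition 1.5], if such a measure exists, then the saddle points equidistribute towards it. Now apply Theorem 5.2. $\square$

## 6. The Wedge Product

We first show that the geometric intersection loses no mass.

**Lemma 6.1.** $\|\dot\mu\|\ge1$.

*Proof.* Fix a product box $P$. Let $\theta\ge0$ be a smooth area form of integral 1 with compact support in $D_{1/2}$. Let $0\le\chi^\pm\le1$ be test functions in the chart which equal 1 near $\mathcal L^\pm\cap\overline D_{1/2}^{\,2}$. Put $\alpha^+=\chi^+\theta(w)$ and $\alpha^-=\chi^-\theta(z)$. If $\tau$ is small, each $\tau$-strip contributes exactly 1 to $\int\alpha^+\wedge f^{n*}\alpha^-$. By Proposition 5.1,

$$\mu(P)\le\liminf_{n\to\infty}\rho^{-n}\int\alpha^+\wedge f^{n*}\alpha^- .$$

We evaluate the limit by the method of [BD, §5]. Any limit $S$ of the currents $\rho^{-n}f^{n*}\alpha^-$ satisfies $0\le S\le C\mu^+$. For a smooth real 1-form $\xi$, the Schwarz inequality gives

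$$\Big|\int\xi\wedge f^{n*}d\alpha^-\Big|^2\le C\int d\chi^-\wedge d^c\chi^-\wedge\theta(z)\cdot\int\beta_n\wedge\beta=O(\rho^n).$$

So $S$ is closed, and by extremality it is a multiple of $\mu^+$. Its mass is $\lim\rho^{-n}\int\alpha^-\wedge f^n_*\beta=\int\alpha^-\wedge\mu^-$. Therefore

$$\mu(P)\le\int\alpha^+\wedge\mu^+\cdot\int\alpha^-\wedge\mu^- .$$

Now shrink the supports of $\chi^\pm$ to the flow boxes. By (L1), the right side tends to $\|\sigma^+\|\,\|\sigma^-\|=\dot\mu(P)$. Since $\dot\mu=\|\dot\mu\|\,\mu$, the Lemma follows. $\square$

**Theorem 6.2.** *We have $\dot\mu=\mu$, and $(\omega^++dd^cg_j)\wedge\mu^-\to\mu$ for every regularizing sequence $g_j$ of $g^+$.*

*Proof.* Let $p$ be as in Theorem 3.3. The forward orbits of points of $W^s_{loc}(p)$ stay away from $I^+$, so $g^+$ is finite there. A set of unstable plaques of positive transverse measure meets $W^s_{loc}(p)$, and on these plaques $g^+\not\equiv-\infty$. This property propagates along leaves. By the ergodicity in (L1), it holds on almost every unstable plaque.

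Choose $C$ so that all the forms $\omega^++C\beta+dd^cg_j$ are positive. Let $\nu$ be a limit of their products with $\mu^-$. Then $\nu$ is a positive measure of mass $1+C$.

On almost every unstable plaque $W$, the restriction of $\omega^++dd^cg_j$ converges to the slice $\mu^+\wedge[W]$. This slice dominates the geometric intersection of $W$ with any uniformly laminar current dominated by $\mu^+$. By Fatou's lemma, $\nu$ dominates the restriction of $\dot\mu+C\beta\wedge\mu^-$ to any flow box of unstable discs. Countably many such flow boxes carry this measure, so

$$\nu\ge\dot\mu+C\beta\wedge\mu^- .$$

By Lemma 6.1, the right side has mass at least $1+C$. Hence equality holds and $\|\dot\mu\|=1$. Subtracting $C\beta\wedge\mu^-$ gives the asserted convergence. $\square$

This proves (a) and completes the proof of the Theorem.
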